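# CAT(0) groups and Kazhdan groups are semistable at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group acting geometrically on a proper CAT(0) space has semistable fundamental group at infinity. Consequently, every boundary of a one-ended CAT(0) group has the shape of a locally connected continuum. By an independent argument we prove semistability for groups with property (T). For finitely presented groups in both classes, $H^2(G;\mathbb ZG)$ is free abelian.

## 1. Introduction

A one-ended space $W$ is *semistable* if any two proper rays in $W$ are properly homotopic. Equivalently, for each compact $K$, the image of $\pi_1(W-M)\to\pi_1(W-K)$ is the same for all sufficiently large compact $M$, with base points taken along a proper ray [Ge, §16.1]. A finitely presented group is semistable if its Cayley 2-complex is semistable at each end.

It is a long-standing question whether every finitely presented group is semistable. Semistability implies that $H^2(G;\mathbb ZG)$ is free abelian [GM]. Whether that always holds is a question attributed to Hopf.

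Semistability is known for hyperbolic groups [BM, Bo, Le, Swa], and it is preserved by graphs of groups with finitely generated edge groups [MT]. Mihalik and Swenson [MS] proved it for one-ended groups hyperbolic relative to one-ended subgroups when the boundary has no cut point. Haulmark and Mihalik [HM] proved it when the peripheral subgroups are semistable. See [M2] for a survey.

The CAT(0) case is recorded as open in [MS, §2] and [GS, Question 4.1]. It was known for groups with isolated flats (Hruska and Ruane [HR]), for cocompactly cubulated groups (Shepherd [She]), and for groups without rank one elements (Geoghegan and Swenson [GS]). We settle it in general.

**Theorem A.** *Every group acting properly and cocompactly by isometries on a proper CAT(0) space is semistable.*

Our second theorem needs no curvature hypothesis.

**Theorem B.** *Let $W_0$ be a finite presentation complex of a group with property (T). Every noncompact connected covering space $W$ of $W_0$ is one-ended and semistable. More precisely, there is $C=C(W_0)$ with the following property. If $K\subset W$ is a subcomplex with $k\ge1$ vertices, then the image of $\pi_1(W-M)\to\pi_1(W-K)$ is the same for all compact $M$ containing the $C\log(k+1)$-neighbourhood of $K$.*

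In particular, every finitely presented Kazhdan group is semistable. Every finitely generated Kazhdan group is a quotient of a finitely presented one [Sha], so it is semistable in the sense of [M1]. Finitely generated groups in general need not be [M3].

**Corollary C.**

1. *If $G$ is a CAT(0) group or a finitely presented Kazhdan group, then $H^2(G;\mathbb ZG)$ is free abelian.*
2. *Every visual boundary of a one-ended CAT(0) group has the shape of a locally connected continuum.*
3. *A group hyperbolic relative to finitely many groups as in (1) is semistable.*

These follow from the theorems by [GM], [GS, §3] and [HM] respectively. We do not settle the question for all finitely presented groups.

**Method.** Geoghegan and Swenson showed that the boundary of a counterexample to Theorem A has a weak cut point whose Tits ball of radius $\pi/2$ separates. We call such a configuration a *wall*. Genuine cut points were excluded in [Swe, PS], following the $\mathbb R$-tree strategy of Bowditch, Levitt and Swarup. Walls, unlike cut points, can cross. The main new step is Lemma 5.1, which shows that a crossing produces a wall of a special kind. This yields a nested family in all cases. In §6 we show that the family is discrete, and in §7 that discreteness is impossible. Theorem B is proved in §8, which depends only on §2.

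## 2. A covering-space criterion

Coverings may be disconnected, but all their fibres have the same cardinality.

**Lemma 2.1.** *Let $W$ be a one-ended proper CAT(0) space or a one-ended locally finite complex, and let $K\subset L$ be compact. Suppose that for every covering $Y\to W-K$ and every section $\sigma$ defined outside a compact set, some section over $W-L$ agrees with $\sigma$ outside a compact set. Then the image of $\pi_1(W-M)\to\pi_1(W-K)$ is the same for all compact $M\supset L$.*

*Proof.* Enlarge $M$ so that $W-M$ is connected, and take the base point there. Let $Y$ be the covering of the unbounded component of $W-K$ given by the image of $\pi_1(W-M)$, extended trivially over the other components. It has a section over $W-M$ through the base point. By hypothesis this section extends over $W-L$. Hence loops in $W-L$ lift to loops, so they lie in the image of $\pi_1(W-M)$. ∎

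## 3. CAT(0) preliminaries

In §§3–7, $G$ is a one-ended group acting geometrically on a proper CAT(0) space $X$. Then $G$ is semistable if and only if $X$ is [GS, §4]. The boundary $Z=\partial X$, with the cone topology, is a continuum. We use the *boundary bumping* theorem: every component of a proper closed subset of $Z$ meets the frontier of that subset.

Write $d_T$ for the Tits metric and $\angle=\min(d_T,\pi)$. Put
$$C(\eta)=\{\xi:d_T(\xi,\eta)\le\pi/2\},\qquad \Omega(\eta)=Z-C(\eta),\qquad \mathcal T(\eta)=\{\xi:d_T(\xi,\eta)<\infty\}.$$
Let $\mathcal I=\{\xi:\mathcal T(\xi)=\{\xi\}\}$ be the set of Tits-isolated points. For $E\subset G$, let $\Lambda E\subset Z$ be the limit set of $Ex$, where $x\in X$.

The following facts are standard [BH]. The metric $d_T$ is complete, CAT(1), and lower semicontinuous on $Z\times Z$. Points at finite Tits distance are joined by Tits geodesics, and these are continuous in $Z$. Thus $C(\eta)$ is a continuum. A Busemann function $b_\eta$ has asymptotic slope $-\cos\angle(\eta,\xi)$ along rays to $\xi$. The group $G$ is finitely presented, and each element $g$ of infinite order has an axis, with endpoints $g^\pm$. Finite subgroups of $G$ have bounded order, so every infinite subgroup contains an infinite finitely generated one.

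We also use the following results.

* **(F1)** [On] If a noncompact proper CAT(0) space admits a geometric action, there is $\lambda$ such that, for all points $o,y$, some ray $\alpha$ from $o$ satisfies $d(\alpha(d(o,y)),y)\le\lambda$. Taking limits, every boundary point is an endpoint of a line.
* **(F2)** [PS] The continuum $Z$ has no cut point. If its Tits diameter exceeds $3\pi/2$, then $G$ has a rank one element.
* **(F3)** [BB, Ha] Endpoints of rank one elements lie in $\mathcal I$. If $G$ has a rank one element, then the pairs $(g^+,g^-)$ of such elements are dense in $Z\times Z$.
* **(F4)** [FNS, Theorem 1.7 and Proposition 1.8] A nonempty closed convex subset of the Tits boundary with diameter at most $\pi/2$ has radius less than $\pi/2$ and a unique circumcentre.

Part (a) of the next lemma is a form of the $\pi$-convergence theorem of [PS].

**Lemma 3.1.**

*(a) If $g_nx\to\zeta$, $g_n^{-1}x\to\zeta'$ and $g_n\xi\to\xi_\infty$, then $\angle(\zeta,\xi_\infty)+\angle(\zeta',\xi)\le\pi$. In particular, $g_n\xi\to\zeta$ whenever $\angle(\zeta',\xi)=\pi$.*

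*(b) If a subgroup $E$ preserves a subset of $\mathcal I$ with at least two points, then $\Lambda E$ lies in the closure of that subset.*

*(c) Let $E\le G$ be infinite and finitely generated, and suppose $E$ fixes $\omega\in Z$.*

1. *If $\Lambda E\subset C(\omega)$, then every point of $\Lambda E$ has Tits distance exactly $\pi/2$ from $\omega$.*
2. *Any two points of $\Lambda E-\{\omega\}$ are joined by a Tits path avoiding $\omega$.*
3. *If $\omega\notin\mathcal I$, then $\Lambda E\subset\mathcal T(\omega)$.*

*Proof.* (a) For $y,y'\in X$, the ideal triangle $(y,g_ny',g_n\xi)$ gives
$$\angle_y(g_ny',g_n\xi)+\angle_{y'}(g_n^{-1}y,\xi)\le\pi .$$
Let $n\to\infty$ and take suprema over $y$ and $y'$.

(b) Apply (a) to a point of the subset other than $\zeta'$.

(c) Let $X_E$ be the closed convex set on which each generator $s$ of $E$ has displacement at most $c$. For large $c$ it contains a ray to $\omega$. The centralizer of $E$ acts cocompactly on $X_E$. Indeed, write points of $X_E$ as $gy$ with $y$ in a fixed compact set. Only finitely many tuples $(g^{-1}sg)_s$ occur, and two elements $g$ giving the same tuple differ by an element of the centralizer.

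By (F1), $X_E$ contains a line from $\omega$ to a point $\omega^-$, and $E$ fixes $\omega^-$. Let $e_n\in E$ satisfy $e_nx\to\zeta$ and $e_n^{-1}x\to\zeta'$. By (a),
$$\angle(\omega,\zeta)+\angle(\omega,\zeta')\le\pi,\qquad \angle(\omega^-,\zeta)+\angle(\omega^-,\zeta')\le\pi .$$
Also $\angle(\omega,\zeta)+\angle(\zeta,\omega^-)\ge\pi$, and likewise for $\zeta'$. So all four inequalities are equalities.

This proves (1). It also proves (2): if $\zeta\ne\omega$, the geodesic from $\zeta$ to $\omega^-$ has length less than $\pi$, so it avoids $\omega$.

For (3) we may assume $\angle(\omega,\zeta)=\pi$, so that $\zeta'=\omega$. Choose $\xi\in\mathcal T(\omega)-\{\omega\}$. A limit point $\xi_\infty$ of $e_n\xi$ lies in $\mathcal T(\omega)$ by semicontinuity, and $\angle(\zeta,\xi_\infty)<\pi$ by (a). ∎

## 4. Walls

**Definition.** A *wall* $(\eta;A,B)$ is a point $\eta\in Z$ together with a partition of $\Omega(\eta)$ into nonempty open sets $A,B$, such that every continuum in $Z$ meeting both $A$ and $B$ contains $\eta$. We call $\eta$ the *centre* and $A,B$ the *sides*.

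The next proposition is a variant of the main result of [GS]. We prove the form that we need.

**Proposition 4.1.** *If $X$ is not semistable, then $Z$ has a wall and $G$ has a rank one element.*

*Proof.* Put $\kappa=2\lambda+1$, with $\lambda$ as in (F1). Let $K$ be the closed ball $B(o,r)$, and let $Y\to X-K$ be a covering with a section $\sigma$ outside a compact set. For a ray $\alpha$ from $o$, let $\tilde\alpha$ be the lift of $\alpha|_{(r,\infty)}$ that eventually agrees with $\sigma$.

Call $t>r+\kappa$ *bad* if there are rays $\alpha,\beta$ from $o$ with $d(\alpha(t),\beta(t))\le\kappa$ such that no lift of $[\alpha(t),\beta(t)]$ joins $\tilde\alpha(t)$ to $\tilde\beta(t)$. Large numbers are not bad.

Suppose that $R>r+\kappa$ and no $t\ge R$ is bad. Given $y$ with $t=d(o,y)>R$, choose $\alpha$ with $d(\alpha(t),y)\le\lambda$, and transport $\tilde\alpha(t)$ along $[\alpha(t),y]$. Balls missing $K$ are simply connected, so the result is independent of $\alpha$ and continuous in $y$. This gives a section over $X-B(o,R)$ that agrees with $\sigma$ far out.

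By Lemma 2.1, for some $K$ there are therefore pairs $(Y_n,\sigma_n)$ having bad numbers $t_n\to\infty$ and no bad number $\ge t_n+1$. We may take $\sigma_n$ to be defined outside $B(o,t_n+1)$.

Let $\alpha_n,\beta_n$ witness that $t_n$ is bad. Translate all the data by elements of $G$, renaming $o,K$ as $o_n,K_n$, and pass to a subsequence. We may then assume that $x_n=\alpha_n(t_n)\to x$ and $o_n\to\eta$. We may also assume that $\alpha_n(t_n+\cdot)$ and $\beta_n(t_n+\cdot)$ converge to lines from $\eta$ to points $a$ and $b$. In particular $\angle(\eta,a)=\angle(\eta,b)=\pi$.

If the ray $[x_n,\xi)$ misses $K_n$, let $f_n(\xi)$ be the initial point of its lift that eventually agrees with $\sigma_n$. The function $f_n$ is locally constant. Any compact subset of $Z-\{\eta\}$ lies in its domain for large $n$.

*Claim: each $\xi\in\Omega(\eta)$ has a neighbourhood on which $f_n$ is constant for all large $n$.*

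Choose $y\in[x,\xi)$ with $b_\eta(y)>b_\eta(x)+3$. For $\xi'$ in a fixed neighbourhood of $\xi$ and for large $n$, the ray $[x_n,\xi')$ passes through $B(y,1)$. For large $n$ this ball lies outside $B(o_n,t_n+1)$, and by convexity so does the rest of the ray. The initial segments of these rays lie in a fixed ball, which misses $K_n$ for large $n$. This proves the claim.

By the claim, for large $n$ we have $f_n(a)=f_n(\alpha_n(\infty))$ and $f_n(b)=f_n(\beta_n(\infty))$. The straight-line homotopy from $[x_n,\beta_n(\infty))$ to $\beta_n|_{[t_n,\infty)}$ is proper and misses $K_n$. Since $t_n$ is bad, it follows that $f_n(a)\ne f_n(b)$.

By the claim and a diagonal argument, a subsequence of the indicator functions of $\{f_n=f_n(a)\}$ converges on $\Omega(\eta)$ to a locally constant function. Let $A\ni a$ and $B\ni b$ be its level sets. On a continuum avoiding $\eta$, the function $f_n$ is constant for large $n$. So such a continuum cannot meet both $A$ and $B$, and $(\eta;A,B)$ is a wall.

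Every Tits path from $a$ to $b$ passes through $\eta$, so $d_T(a,b)\ge2\pi$. Now apply (F2). ∎

It remains to prove the following.

**Theorem 4.2.** *If $G$ has a rank one element, then $Z$ has no wall.*

In §§5–7 we assume that $G$ has a rank one element and that a wall exists. Then $\mathcal I$ is dense, by (F3). No centre lies in $\mathcal I$, since such a centre would be a cut point.

## 5. A nested family

Let $(\eta;A,B)$ be a wall. A point $\zeta\ne\eta$ *faces* $A$ if some continuum avoiding $\eta$ contains $\zeta$ and meets $A$. Points of $A$ face $A$, and no point faces both sides.

Call the side $A$ *detached* if no point of $\mathcal T(\eta)-\{\eta\}$ faces it. In that case $A\cap\mathcal T(\eta)=\emptyset$.

**Lemma 5.1.** *Let $(\eta;A,B)$ and $(\eta';A',B')$ be walls with $\eta\ne\eta'$. Suppose that $\eta'$ does not face $B$ and that $\eta$ does not face $B'$. Then*
$$B\cap C(\eta')=\emptyset=B'\cap C(\eta).$$
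*If $D=B\cap B'$ is nonempty, then $d_T(\eta,\eta')\le\pi/2$, and $D$ is a detached side of a wall with centre $\eta$.*

*Proof.* Suppose $p\in B\cap C(\eta')$. The Tits geodesic from $p$ to $\eta'$ has length at most $\pi/2<d_T(p,\eta)$, so it avoids $\eta$. Then $\eta'$ faces $B$, a contradiction. The other equality is symmetric.

Assume $D\neq\emptyset$. A point of $\overline D-C(\eta)$ lies in $B$, hence outside $C(\eta')$, hence in $B'$. By symmetry, the frontier of the open set $D$ lies in $C(\eta)\cap C(\eta')$. The hypothesis on facing also gives:

$(\dagger)$ A continuum meeting $D$ contains both of $\eta,\eta'$ or neither.

By boundary bumping, some continuum in $\overline D$ meets both $D$ and its frontier. Its union with $C(\eta')$ is a continuum containing $\eta'$, and hence containing $\eta$. Since $\eta\notin D$, we get $\eta\in C(\eta')$.

The set $D$ is open and closed in $\Omega(\eta)$, and it misses $A$. Let $F$ be a continuum that meets $D$ and avoids $\eta$. By $(\dagger)$ it avoids $\eta'$, so it misses $A$ and $A'$. Thus $F\cap\Omega(\eta)\subset B-A'=D$. This shows that $(\eta;D,\Omega(\eta)-D)$ is a wall.

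Finally, suppose that such an $F$ meets $\mathcal T(\eta)$. Follow a Tits path from $F$ towards $\eta$ until it first meets $\{\eta,\eta'\}$. Adding this path to $F$ contradicts $(\dagger)$. So $D$ is detached. ∎

We now define *nodes*, in one of two ways.

* **Case I: no wall has a detached side.** Fix a centre $\eta_0$. The nodes are the singletons $\{g\eta_0\}$, $g\in G$.
* **Case II: some wall, with centre $\eta_0$, has a detached side.** The nodes are the Tits components $g\mathcal T(\eta_0)$, $g\in G$.

A *wall at* a node $v$ is any wall whose centre lies in $v$.

For walls at distinct nodes, the set $D$ in Lemma 5.1 is empty in both cases. Moreover $\eta'$ must face a side of $(\eta;A,B)$. Otherwise Lemma 5.1 would apply with either side in the role of $B$, and $B'$ would miss $A$, $B$ and $C(\eta)$. All points of the node of $\eta'$ face the same side, since they are joined by paths avoiding $\eta$. We have shown:

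$(\ddagger)$ Let $(\eta;A,B)$ and $(\eta';A',B')$ be walls at distinct nodes $v,v'$. Then $v'$ faces exactly one side, say $A$, and $v$ faces exactly one side, say $A'$. Furthermore $B\subset A'$.

Let $\mathcal S$ be the disjoint union of $\mathcal I$ and the set of nodes. For a node $v$, every element of $\mathcal S-\{v\}$ faces exactly one side of each wall at $v$. Call two such elements equivalent if they face the same side of every wall at $v$. The equivalence classes are the *directions at $v$*.

Two subsets $H,H'$ of $\mathcal S$ are *nested* if one of the sets $H\cap H'$, $H-H'$, $H'-H$, $(H\cup H')^c$ is empty. A subset is *fat* if it contains $\mathcal I\cap U$ for some nonempty open $U\subset Z$.

**Lemma 5.2.** *Let $v\ne v'$ be nodes. Let $k$ be the direction at $v$ containing $v'$, and let $k'$ be the direction at $v'$ containing $v$. Then $k\cup k'=\mathcal S$.*

*Proof.* Suppose $u\notin k\cup k'$. Choose walls as in $(\ddagger)$ such that $u$ faces $B$ and $B'$. Some continuum avoiding $\eta$ joins $u$ to $B$. It avoids $\eta'$, because $\eta'$ does not face $B$. Since $B\subset A'$, it shows that $u$ faces $A'$, a contradiction. ∎

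Thus directions at distinct nodes are disjoint if neither contains the other's node. This has the following consequences.

* Any two directions are nested, and a direction determines its node.
* If $h\subsetneq h'$ are directions at $v$ and $v'$, then $v\neq v'$, $v\in h'$ and $v'\notin h$.
* A direction containing a node is fat. Indeed $k\supset k'^c$, and the complement of any direction is fat, because it contains the points of $\mathcal I$ in one side of a wall.

**Lemma 5.3.** *Suppose that $H$ and $H^c$ are fat and that the translates of $H$ are pairwise nested. Then some rank one element $g$ satisfies $g^+\in H$ and $gH\subsetneq H$.*

*Proof.* By (F3), choose $g$ with $g^+$ and $g^-$ in open sets witnessing the fatness of $H$ and $H^c$. Then $g^+\in H\cap g^nH$ and $g^-\notin H\cup g^nH$. Any other $\xi\in H\cap\mathcal I$ lies outside $g^nH$ for large $n$, since $g^{-n}\xi\to g^-$. Nestedness gives $g^nH\subsetneq H$. Replace $g$ by $g^n$. ∎

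**Lemma 5.4.** *Let $H$ be a fat direction or the complement of one, and suppose $gH\subsetneq H$. Then $g$ has infinite order, and $g^+,g^-$ lie in opposite sides of a wall. For each $\xi\in\mathcal I-\{g^\pm\}$, we have $g^n\xi\in H$ and $g^{-n}\xi\notin H$ for all large $n$.*

*Proof.* We may assume that $H$ is a direction, at a node $v$. Clearly $g$ has infinite order. We have $gv\in H$, while $g^{-1}v$ lies in another direction $k$ at $v$. Choose a wall $(\eta;A,B)$ at $v$ such that $H$ faces $A$ and $k$ faces $B$.

By Lemma 5.2, $k\cup g^{-1}H=\mathcal S$, so $g^{-1}k\subset k$. Iterating $g$ on points of $H\cap\mathcal I$, and $g^{-1}$ on points of $k\cap\mathcal I$, gives $g^+\in\overline A$ and $g^-\in\overline B$.

Suppose $g^+\in C(\eta)$. Then $g^{-1}\eta$, $\eta$ and $g\eta$ have the same finite Tits distance from $g^+$. In Case II this contradicts $gv\ne v$. In Case I the geodesics from $g^+$ to $g^{\pm1}\eta$ avoid $\eta$. So $g\eta$ and $g^{-1}\eta$ face the same side, again a contradiction. Hence $g^+\in A$, and similarly $g^-\in B$.

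For large $n$ we therefore have $g^{-n}\xi\in B$, so $g^{-n}\xi\notin H$. Likewise $g^{n-1}\xi\in A$, so $g^{n-1}\xi\notin k$, and hence $g^n\xi\in H$. ∎

## 6. The family is discrete

An action on an $\mathbb R$-tree by homeomorphisms is *non-nesting* if no element maps an arc properly into itself. A subgroup is *elliptic* if it fixes a point. We use three results.

* **(T1)** [Le, Theorem 1] Let a finitely presented group have a non-nesting action on an $\mathbb R$-tree $T$ with no global fixed point. Then it acts isometrically on an $\mathbb R$-tree $T_0$ with no global fixed point, so that any subgroup fixing an arc of $T_0$ fixes an arc of $T$. Finitely many prescribed finitely generated subgroups that are elliptic in $T$ may be required to be elliptic in $T_0$.
* **(T2)** [BF], [Gu, Theorem 5.1 and Corollary 5.2] Let a finitely generated group act isometrically on an $\mathbb R$-tree, with no global fixed point and with arc stabilizers of bounded finite order. Then it preserves a line, or it splits over a virtually cyclic group relative to any given finite family of elliptic subgroups.
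* **(T3)** [GL, Theorem 2.16 and §6] A one-ended finitely presented group has a JSJ decomposition, possibly trivial, with two-ended edge groups and finitely generated vertex groups. Each vertex group is virtually $\mathbb Z^2$, or quadratically hanging (QH) with finite fibre, or *rigid*. A rigid vertex group has no splitting over a virtually cyclic group relative to its incident edge groups.

**Proposition 6.1.** *Let $h$ be a fat direction, and let $\mathcal H_0=\{gh,gh^c:g\in G\}$. Only finitely many members of $\mathcal H_0$ lie between any two members, under inclusion.*

*Proof.* Suppose not. The members between two given ones are totally ordered, by nestedness. After taking complements if necessary, there is therefore a chain $H_1\subsetneq H_2\subsetneq\cdots$ in $\mathcal H_0$ contained in a member of $\mathcal H_0$. Put
$$H=\bigcup_i H_i,\qquad \mathcal H=\{gH,gH^c:g\in G\}.$$
Both $H$ and $H^c$ are fat. Nestedness passes to pointwise limits, so the members of $\mathcal H\cup\mathcal H_0$ are pairwise nested.

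**Step 1: Lemma 5.4 also holds for members of $\mathcal H$.**

It suffices to treat $H$. Suppose $gH\subsetneq H$. For large $i$ the sets $H_i\cap gH_i$, $H_i-gH_i$ and $(H_i\cup gH_i)^c$ are nonempty. Hence $gH_i\subsetneq H_i$, and Lemma 5.4 applies to $H_i$.

Choose $\xi_0\in\mathcal I-H$ different from $g^\pm$, and choose $m\ge 0$ with $\xi_0\in g^{-m}H_i$. The sets $H$ and $g^{-m}H_i$ meet, and both omit $g^{-n}\xi_0$ for large $n$. Only the second contains $\xi_0$. So $H_i\subset H\subset g^{-m}H_i$, and the conclusions for $H_i$ pass to $H$.

**Step 2: the stabilizer of $H$ is finite.**

Let $gH=H$. For large $i$ the sets $H_i$ and $gH_i$ meet and both miss $H^c$, so one contains the other. If they differed, Lemma 5.4 would put all of $\mathcal I-\{g^\pm\}$ in $H$, although $H^c$ is fat. Thus $gH_i=H_i$ for all large $i$.

Suppose the stabilizer is infinite. Then an infinite finitely generated subgroup $E$ preserves $H_i$ for all large $i$. So $E$ preserves fat directions $h_1\subsetneq h_2\subsetneq h_3\subsetneq h_4$, and it fixes their nodes $v_1,\dots,v_4$.

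For $j\le3$, let $k_j$ be the direction at $v_j$ containing $v_{j+1}$. Choose a wall $(\eta_j;A_j,B_j)$ at $v_j$ such that $h_j$ faces $A_j$ and $k_j$ faces $B_j$. Both directions are fat and $E$-invariant. By Lemma 3.1(b),
$$\Lambda E\subset\overline{A_j}\cap\overline{B_j}\subset C(\eta_j).$$

In Case II this is impossible, because $C(\eta_1)\cap C(\eta_2)=\emptyset$.

In Case I the group $E$ fixes each $\eta_j$. By Lemma 3.1(c), a point $\zeta\in\Lambda E$ has distance exactly $\pi/2$ from each $\eta_j$. So the geodesics from $\zeta$ to $\eta_1$ and to $\eta_3$ avoid $\eta_2$. But $\eta_1$ faces $A_2$ and $\eta_3$ faces $B_2$, a contradiction.

**Step 3: an $\mathbb R$-tree.**

Let $\overline T$ be the set of functions $p:\mathcal H\to[0,1]$ such that
$$p(J^c)=1-p(J),\qquad\text{and}\qquad J\subsetneq J'\ \Longrightarrow\ p(J)=0\text{ or }p(J')=1 .$$
For a finite subfamily closed under complements, these conditions define the dual finite tree. The space $\overline T$ is the inverse limit of these trees, so it is a continuum.

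Choose summable positive weights $\epsilon_J$. The metric $\sum_J\epsilon_J|p(J)-q(J)|$ induces the product topology. It satisfies the four-point condition, being a limit of tree pseudometrics. So $\overline T$ is an $\mathbb R$-tree, and every coordinate is monotone along every arc.

Each set $e_J=\{p:0<p(J)<1\}$ is an open arc, and every arc of $\overline T$ contains a subarc of some $e_J$. Let $T$ be the convex hull of $\bigcup_J e_J$. The group $G$ acts on $T$ by homeomorphisms, via $(gp)(J)=p(g^{-1}J)$. Arc stabilizers are finite, by Step 2. We record two properties.

(i) *If $gJ\subsetneq J$ and $p\in T$, then $p(g^nJ)=0$ and $p(g^{-n}J)=1$ for large $n$.*

If $p\in e_{J'}$ and $p(g^nJ)>0$, then $g^nJ$ contains $J'$ or $J'^c$. This fails for large $n$, by Step 1. The second assertion is symmetric. Both extend to all of $T$ by monotonicity.

(ii) *Suppose that $p\ne gp$ and $gp\in[p,g^2p]$. Then every $J$ with $p(J)<(gp)(J)$ satisfies $gJ\subsetneq J$.*

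Since $(gp)(J)>(gp)(gJ)$, we cannot have $J\subset gJ$. The coordinates $J$ and $gJ$ are both strictly larger at $g^2p$ than at $p$. This excludes $J\subset gJ^c$ and $gJ^c\subset J$. Nestedness now gives (ii).

By Lemma 5.3 and (i), $G$ fixes no point of $T$.

The action is non-nesting. Otherwise, after squaring, some $g$ maps an arc $[p,q]$ into itself, preserving its orientation and moving $p$. Take $J$ as in (ii). Then $q(g^nJ)\ge(gp)(J)>0$ for all $n\ge0$, contrary to (i).

If an element $g$ fixes no point of $T$, then the median $p$ of any triple $g^{-1}y,y,gy$ satisfies the hypothesis of (ii). By Step 1, $g$ then has infinite order, and $g^+,g^-$ lie in opposite sides of a wall.

**Step 4: elements that separate the boundary are elliptic.**

Suppose that $Z-\{g^\pm\}$ is disconnected. Then $Z$ is the union of two proper closed sets meeting exactly in $\{g^\pm\}$. Both are connected, since $Z$ has no cut point. Any other point $\eta$ is avoided by one of them. So no wall has $g^+$ and $g^-$ in opposite sides, and $g$ is elliptic in $T$.

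This applies whenever an axis of $g$ has a closed neighbourhood $N$ of finite radius such that two components of $X-N$ contain points arbitrarily far from $N$. Indeed, a ray from a base point on the axis to $\xi\ne g^\pm$ leaves the convex set $N$ and never returns. The component that it enters is locally constant in $\xi$, and by (F1) at least two components occur.

In particular, this applies to every infinite-order element of an edge group or QH vertex group in (T3). For an edge group, the two sides come from the splitting. For a QH group, the vertex space is a convex subset of $\mathbb H^2$, and the rest of the tree of spaces is attached along its boundary lines. The axis of a non-peripheral element misses those lines, so it separates the tree of spaces as required. A peripheral element has a power in an edge group, because $G$ is one-ended.

**Step 5: conclusion.**

We follow Swarup's argument [Swa]. Choose finite generating sets for the edge groups and QH vertex groups. The generators and their pairwise products are elliptic in $T$, by Steps 3 and 4. Apply (T1), keeping these elements elliptic. By Serre's lemma, the edge groups and QH groups are elliptic in $T_0$.

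Arc stabilizers of $T_0$ are finite. Hence an infinite elliptic subgroup has a unique fixed point.

Suppose that another vertex group $V$ is not elliptic. Then $V$ is virtually $\mathbb Z^2$ or, by (T2), it acts on a line with finite kernel. In either case it is virtually abelian. The one-ended group $G$ has a rank one element, so $V\neq G$. Therefore $V$ contains an edge group. A finite-index abelian subgroup of $V$ then centralizes an infinite elliptic subgroup, and so fixes its unique fixed point. Hence $V$ is elliptic after all.

All vertex groups are now elliptic. Adjacent vertex groups share an infinite subgroup, so they have the same fixed point. Thus $G$ fixes a point of $T_0$, a contradiction. ∎

## 7. The discrete case is impossible

**Lemma 7.1.** *There are a wall $(\eta;A,B)$ at a node $v$, a fat direction $h$ at $v$ facing $A$, and a point $\omega$ fixed by $\Sigma=\operatorname{Stab}(h)$, with $d_T(\omega,\eta)<\pi/2$, such that every infinite finitely generated $E\le\Sigma$ has the following properties.*

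*(a) Every point of $\Lambda E$ has Tits distance $\pi/2$ from $\omega$ and does not face $A$.*

*(b) If $z\in G$ centralizes $E$, then $zh=h$ or $zh\cap h=\emptyset$.*

*Proof.* Put $\eta=\eta_0$. We choose the side $A$ below. Given $A$, (F3) and Lemma 3.1(a) provide $g$ with $g\eta\in A$. In both cases we will have $gv\neq v$, and we take $h$ to be the direction at $v$ containing $gv$. Note that $\Sigma$ fixes $v$, and that an element centralizing $E$ fixes $\Lambda E$ pointwise.

*Case I.* Take any wall with centre $\eta$, and put $\omega=\eta$. Consider the points of $\Lambda E-\{\eta\}$, as $E$ ranges over all infinite finitely generated subgroups fixing $\eta$. Any two such subgroups lie in a third. By Lemma 3.1(c), any two of these points are joined by a path avoiding $\eta$. So we can name the sides so that none of these points faces $A$.

Let $E\le\Sigma$. By Lemma 3.1(b), $\Lambda E\subset\overline A$. Since $\Lambda E$ misses $A$, it lies in $C(\eta)$. Lemma 3.1(c) gives (a).

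If $z\eta=\eta$, then (b) is clear. Otherwise, a point $\zeta\in\Lambda E$ has distance $\pi/2$ from $\eta$ and from $z^{\pm1}\eta$. The geodesics from $\zeta$ to $z^{\pm1}\eta$ avoid $\eta$, so $z^{\pm1}\eta$ do not face $A$. Thus $zv\notin h$ and $v\notin zh$, and the two directions are disjoint.

*Case II.* Let $A$ be a detached side. For $g\in\Sigma$, the detached sides $A$ and $gA$ both contain $h\cap\mathcal I$, and their centres lie in the same Tits component $v$. Lemma 5.1 gives $d_T(\eta,g\eta)\le\pi/2$.

Let $Q$ be the intersection of all balls $C(\zeta)$ containing $\Sigma\eta$. It is closed, convex and $\Sigma$-invariant. If $q\in Q$, then $q\in C(g\eta)$ for every $g\in\Sigma$, so $Q\subset C(q)$. Thus $Q$ has diameter at most $\pi/2$. Let $\omega$ be its circumcentre, given by (F4). Then $\Sigma$ fixes $\omega$, and $d_T(\omega,\eta)<\pi/2$.

Let $\zeta\in\Lambda E$. By Lemma 3.1(c), $\zeta\in v$. For every $g\in\Sigma$ we have $\zeta\in\overline{gA}$, by Lemma 3.1(b). As $gA$ misses $v$, we get $\zeta\in C(g\eta)$. Hence $Q\subset C(\zeta)$, and so $\zeta\in C(\omega)$. Now Lemma 3.1(c) and detachedness give (a).

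Finally, $z$ fixes $\zeta\in v$, so $z$ fixes $v$. This gives (b). ∎

**Proof of Theorem 4.2.** Take the data of Lemma 7.1. By Proposition 6.1 and [D1, Theorem 2.1], the translates of $h$ and $h^c$ correspond to the half-trees of a simplicial $G$-tree. The correspondence respects inclusions and complements.

Fix a vertex $o$ of this tree and a Cayley graph of $G$ for a finite presentation. Let $P$ be the set of $g\in G$ such that $go$ lies in the half-tree of $h$. Then $P$ is $\Sigma$-invariant, and $zP\cap P=\emptyset$ whenever $zh\cap h=\emptyset$.

Let $\delta P$ be the set of Cayley graph edges with exactly one endpoint in $P$. It consists of finitely many $\Sigma$-orbits, because for each generator $s$ only finitely many half-trees separate $o$ from $so$.

By Lemma 5.3, choose $g$ with $gh\subsetneq h$ and $g^+\in A$. This element translates the tree across the edge corresponding to $h$. So for large $n$, the elements $g^n$ lie in one component $U$ of $P$, while $g^{-n}\notin P$. Since $G$ is one-ended, $\delta P$ is infinite. Hence $\Sigma$ is infinite. Fix an infinite finitely generated $E\le\Sigma$.

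*The group $\Sigma$ preserves $b_\omega$.* Each $e\in\Sigma$ changes $b_\omega$ by an additive constant. If the constant were nonzero, $e$ would have an axis along which $b_\omega$ has nonzero slope. This contradicts Lemma 7.1(a) for $\langle e\rangle$.

*A ray to $\omega$ eventually stays outside $P$.* Let $(g_n)$ be an edge path in $G$ such that $g_nx$ tends to $\omega$ within bounded distance of a ray. Since $E$ fixes $\omega$, the elements $g_n^{-1}sg_n$ take finitely many values for each generator $s$ of $E$.

Suppose that infinitely many $g_n$ lie in $P$. Then for some $m$ and infinitely many $n$, we have $g_m,g_n\in P$, and $z_n=g_ng_m^{-1}$ centralizes $E$. As $g_n\in P\cap z_nP$, Lemma 7.1(b) gives $z_n\in\Sigma$. So $b_\omega(g_nx)=b_\omega(g_mx)$, although $b_\omega(g_nx)\to-\infty$. This is a contradiction.

*A finitely generated subgroup of $\Sigma$ separates $\omega$ from $g^+$.* Let $V$ be the component of $G-U$ containing the tail of $(g_n)$. Both $V$ and $G-V$ are connected and infinite, and $\delta V\subset\delta P$.

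Call two edges adjacent if they lie on a common relator loop. Each adjacency component of $\delta V$ is a mod 2 cocycle on the Cayley 2-complex, and hence a coboundary. Since $V$ and $G-V$ are connected, there is only one such component. So $\delta V$ lies in a single adjacency component $\tau$ of $\delta P$.

The stabilizer $E_0$ of $\tau$ in $\Sigma$ acts properly and cocompactly on the connected adjacency graph of $\tau$. Therefore $E_0$ is finitely generated. It is infinite, because $G$ is one-ended.

The closed sets $L_1=\Lambda V$ and $L_2=\Lambda(G-V)$ cover $Z$, and
$$L_1\cap L_2\subset\Lambda E_0 .$$
To see this, take sequences in $Vx$ and in $(G-V)x$ converging to the same point $\zeta$. Corresponding terms can be joined by paths converging to $\zeta$: follow their geodesics towards $x$ until these are close, and then cross over. Each such path passes uniformly close to $E_0x$.

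*The contradiction.* We have $\omega\in L_1$. The Tits geodesic from $\omega$ to $\eta$ has length less than $\pi/2$, so it misses $\Lambda E_0$, by Lemma 7.1(a). Being connected, it misses $L_2$. Thus $\eta\notin L_2$.

On the other hand, $g^+\in A\cap L_2$. By boundary bumping, the component of $g^+$ in $L_2$ meets $L_1\cap L_2\subset\Lambda E_0$. So a point of $\Lambda E_0$ faces $A$. This contradicts Lemma 7.1(a). ∎

**Proof of Theorem A.** The one-ended case follows from Proposition 4.1 and Theorem 4.2. In general, $G$ is a finite graph of groups with finite edge groups and with finite or one-ended vertex groups [D2]. The vertex groups are CAT(0), by the convex splitting theorem of [HR], so they are semistable. Hence $G$ is semistable, by [MT]. ∎

## 8. Kazhdan groups

The notation of this section is independent of §§3–7. We smooth a section by a random walk and then round it. Kun [Ku] used such a procedure for subsets of sofic approximations.

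Let $G=\langle S\mid\mathcal R\rangle$ be a finite presentation of a Kazhdan group, and let $F$ be the free group on $S$. Put
$$d=2|S|,\qquad \Delta=\sum_{s\in S}(1-s)^*(1-s).$$
By Ozawa's theorem [Oz], there are $0<\lambda<2d$ and finitely many $\xi_i\in\mathbb RG$ with
$$\Delta^2-\lambda\Delta=\sum_i\xi_i^*\xi_i\quad\text{in }\mathbb RG .$$
Each $\xi_i$ has augmentation zero. Lift the $\xi_i$ to $\mathbb RF$, and put
$$\Theta=\Delta^2-\lambda\Delta-\sum_i\xi_i^*\xi_i\in\mathbb RF .$$
Then $\Theta$ maps to zero in $\mathbb RG$.

Let $V$ be the vertex set of the covering space $W$. It is an infinite transitive right $G$-set. On $\ell^2(V)$ we have $\Delta^2\ge\lambda\Delta$ and $\ker\Delta=0$, so
$$\lambda\|\phi\|^2\le\langle\Delta\phi,\phi\rangle\qquad(\phi\in\ell^2(V)).\tag{1}$$

A *bundle with defect $N\subset V$* is a right $F$-set $Y$ with an equivariant surjection $Y\to V$, such that all relators fix all points lying over $V-N$. For a set-theoretic section $\sigma:V\to Y$, call the edge $(x,s)$ *broken* if $\sigma(xs)\ne\sigma(x)s$. Let $B(\sigma)$ be the set of broken edges.

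**Lemma 8.1.** *There are constants $w$ and $C_1\ge 1$, depending only on the presentation, with the following property. Suppose $B(\sigma)$ is finite, and let $m$ be the number of broken edges within distance $w$ of the defect. Then some section $\sigma'$, differing from $\sigma$ at finitely many vertices, satisfies*
$$|B(\sigma')|\le\tfrac12|B(\sigma)|+C_1m .$$

*Proof.* Let $F$ act on functions on $Y$ by $(gf)(y)=f(yg)$. Put
$$f_j=\Bigl(1-\frac{\Delta}{2d}\Bigr)^j\,1_{\sigma(V)} .$$
Each $f_j$ is a probability vector on every fibre. It differs from $f_0$ at only finitely many points, all lying over the $j$-neighbourhood of $B(\sigma)$. Thus $af_j$ is finitely supported whenever $a\in\mathbb RF$ has augmentation zero, and all the pairings below are finite sums.

Define the energy
$$\mathcal E(f)=\sum_{s\in S}\|(1-s)f\|^2=\langle\Delta f,f\rangle .$$
Then $\mathcal E(f_0)=2|B(\sigma)|$. Using $\|\Delta\|\le2d$ and the definition of $\Theta$, we get
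$$\mathcal E(f_{j+1})\le\mathcal E(f_j)-\frac{\|\Delta f_j\|^2}{2d},\qquad \|\Delta f_j\|^2\ge\lambda\mathcal E(f_j)+\langle\Theta f_j,f_j\rangle .$$

There is a constant $\ell$ such that $\Theta f_j$ vanishes over a vertex $x$ unless $x$ lies both within $\ell$ of the defect and within $j+\ell$ of a broken edge. The first restriction holds because words occurring in $\Theta$ that are equal in $G$ act identically far from the defect. The second holds because $\Theta$ has augmentation zero. Each fibre contributes at most $\|\Theta\|_1$ to $|\langle\Theta f_j,f_j\rangle|$.

Fix an integer $q$, and set $w=q+2\ell$. For $j<q$, the quantity $|\langle\Theta f_j,f_j\rangle|$ is then at most a constant times $m$. Hence
$$\mathcal E(f_q)\le2\Bigl(1-\frac\lambda{2d}\Bigr)^q|B(\sigma)|+c_qm ,\tag{2}$$
where $c_q$ depends only on $q$ and the presentation.

Let $\sigma'(x)$ maximize $f_q$ on the fibre over $x$, and put $\phi(x)=1-f_q(\sigma'(x))$. Then $\sigma'=\sigma$ and $\phi=0$ outside a finite set. Also
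$$|\phi(x)-\phi(xs)|\le\max_{y\text{ over }x}|f_q(y)-f_q(ys)| .$$
So (1) gives $\lambda\|\phi\|^2\le\mathcal E(f_q)$. In particular, at most $16\mathcal E(f_q)/\lambda$ vertices have $\phi>1/4$.

A broken edge of $\sigma'$ with $\phi\le1/4$ at both endpoints contributes at least $1/4$ to $\mathcal E(f_q)$. Therefore
$$|B(\sigma')|\le\Bigl(\frac{16d}{\lambda}+4\Bigr)\mathcal E(f_q).$$
Choose $q$ large and apply (2). ∎

**Proof of Theorem B.** Apply Lemma 8.1 repeatedly to the trivial two-sheeted bundle, whose defect is empty. This shows that every subset of $V$ with finite coboundary is finite or cofinite. So $W$ is one-ended.

Let $K$ be a subcomplex with $k$ vertices. Consider a covering of $W-K$ with a section $\sigma$ outside a compact set. Restrict the covering to the vertices and edges that miss $K$, and extend it arbitrarily to a covering of the 1-skeleton of $W$. This gives a bundle whose defect lies within distance $\ell_0$ of $K$, where $\ell_0$ bounds the lengths of the relators.

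Extend $\sigma$ arbitrarily to $V$. Then change it at finitely many vertices so as to minimize $|B(\sigma)|$. Lemma 8.1 and minimality give $|B(\sigma)|\le C_2k$, where $C_2$ depends only on the presentation.

Let $m(r)$ be the number of broken edges at distance greater than $r$ from $K$. Change the bijections between fibres over the remaining broken edges so that these become unbroken. The new bundle has defect within distance $r+\ell_0$ of $K$, and in it $\sigma$ has exactly $m(r)$ broken edges.

Put $w'=w+\ell_0$. By Lemma 8.1, some finite modification $\sigma'$ of $\sigma$ has at most
$$\tfrac12m(r)+C_1\bigl(m(r)-m(r+w')\bigr)$$
broken edges in the new bundle. In the original bundle, $\sigma'$ has at most $|B(\sigma)|-m(r)$ further broken edges. Minimality of $\sigma$ therefore gives
$$m(r+w')\le\Bigl(1-\frac1{2C_1}\Bigr)m(r).$$

Since $m(r)$ is an integer and $m(0)\le C_2k$, we have $m(r)=0$ for some $r\le C_3\log(k+1)$. Then $\sigma$ defines a continuous section over all cells whose vertices lie at distance greater than $r$ from $K$. Lemma 2.1 completes the proof. ∎
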